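\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{qus}[thm]{Question}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}

\begin{document}

\title[Slow mixing on hyperbolic attractors]{Slow Mixing and Joint Integrability on Hyperbolic Attractors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the rate of mixing of a smooth flow on a uniformly hyperbolic attractor. We show that every closed manifold of dimension at least three carries a $C^\infty$ Axiom A flow with a topologically mixing attractor on which no equilibrium state mixes exponentially, and that the mixing can be arbitrarily slow. This disproves the Bowen--Ruelle conjecture for attractors. The strong foliations of the examples are jointly integrable and the stable one is smooth, which answers a question of Daltro and Varandas. Arbitrarily slow mixing also occurs for polynomial vector fields on $\R^3$. Finally, we determine which attractors become mixing and jointly integrable after a time change.
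\end{abstract}


\maketitle

\tableofcontents

\section{Introduction}

This paper concerns the decay of correlations on attractors of hyperbolic flows and its relation to the integrability of the strong bundles. Let $\varphi_t$ be the flow of a $C^\infty$ vector field $X$ on a manifold $M$. A compact invariant set $\Lambda$, not reduced to one orbit, is a \emph{hyperbolic attractor} if it is transitive, attracts a neighborhood of itself, and has a hyperbolic splitting $T_\Lambda M=E^s\oplus\R X\oplus E^u$; see Section \ref{attractors}. For an invariant probability measure $\mu$ on $\Lambda$ and a real function $v$, put
\[
\rho_{\mu,v}(t)=\int v\cdot (v\circ\varphi_t)\,d\mu-\Big(\int v\,d\mu\Big)^2 .
\]
We say that $\mu$ \emph{mixes exponentially} if for every $C^\infty$ function $v$ there is $c>0$ with $\rho_{\mu,v}(t)=O(e^{-ct})$ as $t\to+\infty$. The usual definitions, with H\"older or $C^k$ observables, imply this one.

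The ergodic theory of these flows goes back to Bowen and Ruelle \cite{BR}. Equilibrium states of a topologically mixing basic set are mixing, and it was expected that they mix exponentially, as they do for diffeomorphisms. Ruelle \cite{Ru} and Pollicott \cite{Po} showed that this is false for suspended horseshoes with a locally constant roof function. Their construction uses a totally disconnected cross-section, whereas an attractor contains whole unstable manifolds. For attractors the conjecture has remained open. We quote it from Daltro and Varandas \cite[Conjecture 2]{DV}, who trace it to Ruelle.

\begin{conj}[Bowen--Ruelle conjecture for attractors]\label{BRconj}
On a topologically mixing attractor of an Axiom A flow, all equilibrium states mix exponentially.
\end{conj}

Much of the evidence comes from Anosov flows, where $\Lambda=M$. Following work of Chernov \cite{Ch}, Dolgopyat \cite{D1} proved exponential mixing of the SRB measure when the strong foliations are $C^1$ and not jointly integrable. Liverani \cite{Li} treated contact Anosov flows, and Butterley and War \cite{BW} found open sets of exponentially mixing Anosov flows. Tsujii and Zhang \cite{TZ} proved Conjecture \ref{BRconj} for all $C^\infty$ Anosov flows in dimension three.

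For general basic sets, superpolynomial mixing is prevalent by Dolgopyat \cite{D2}, and it holds on an open and dense set of flows by Field, Melbourne and T\"or\"ok \cite{FMT}. Ara\'ujo, Butterley and Varandas \cite{ABV} constructed open sets of exponentially mixing attractors. Further criteria for attractors, all based on non-integrability, are given in \cite{AM,Ar,DV}.

We show that Conjecture \ref{BRconj} is false in every dimension in which it makes sense, and that no weaker rate can be substituted for the exponential one.

\begin{thm}\label{slow}
Let $M$ be a closed manifold with $\dim M\geq3$, and let $\epsilon(t)$ be a positive function tending to $0$ as $t\to+\infty$. There is a $C^\infty$ Axiom A flow on $M$ with a topologically mixing hyperbolic attractor $\Lambda$ with the following property. For every invariant probability measure $\mu$ on $\Lambda$, some $C^\infty$ function $v$ satisfies
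\begin{equation}\label{eq-slow}
\limsup_{t\to+\infty}\frac{|\rho_{\mu,v}(t)|}{\epsilon(t)}=\infty .
\end{equation}
\end{thm}

This applies in particular to the SRB measure and to the measure of maximal entropy. Thus the theorem of Tsujii and Zhang does not extend from three-dimensional Anosov flows to three-dimensional attractors. Our attractors are proper subsets of $M$, and we do not settle the conjecture for Anosov flows in higher dimensions.

The geometric side of the problem is joint integrability. Plante \cite{Pl} proved that a codimension-one Anosov flow with jointly integrable strong foliations is a suspension with constant roof, and so is not mixing. Daltro and Varandas \cite{DV} proved exponential mixing of all equilibrium states for attractors that are not jointly integrable, provided that $\dim E^u=1$ and the stable bundle is $C^{1+\gamma}$ for some $\gamma>0$. In this class the conjecture would therefore follow from an analogue of Plante's theorem, and they asked for one.

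\begin{qus}\cite[Section 2]{DV}\label{DVq}
Suppose that a topologically mixing Axiom A attractor in dimension three has a smooth strong stable foliation. Must its strong foliations fail to be jointly integrable?
\end{qus}

The answer is negative.

\begin{thm}\label{integrable}
Every closed manifold of dimension at least three carries a $C^\infty$ Axiom A flow with a topologically mixing hyperbolic attractor such that $\dim E^u=1$, the strong stable foliation of the basin is $C^\infty$, and the strong foliations are jointly integrable.
\end{thm}

Slow mixing does not depend on the flexibility of the $C^\infty$ category. It occurs in a pencil of polynomial differential equations, where the rate is governed by the arithmetic of the parameter. Recall that an irrational number $\alpha$ is \emph{Liouville} if for every $n$ the inequality $|p-q\alpha|\leq q^{-n}$ has infinitely many integer solutions with $q\geq1$. We call the other irrational numbers \emph{Diophantine}.

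\begin{thm}\label{polynomial}
There are polynomial vector fields $X,Y$ on $\R^3$ and $\alpha_0>0$ such that, for $|\alpha|<\alpha_0$, the field $X+\alpha Y$ has a jointly integrable hyperbolic attractor $\Lambda_\alpha$ with the following properties:
\begin{enumerate}
\item if $\alpha$ is rational, then $\Lambda_\alpha$ is not topologically mixing;
\item if $\alpha$ is Diophantine, then every equilibrium state mixes faster than any power of $t$, but not exponentially;
\item if $\alpha$ is Liouville, then every equilibrium state $\mu$ is mixing, but there is a $C^\infty$ function $v$ such that $\rho_{\mu,v}(t)$ is not $O(t^{-b})$ for any $b>0$.
\end{enumerate}
Moreover, for each positive function $\epsilon(t)\to0$ there is a residual set of parameters for which every equilibrium state satisfies \eqref{eq-slow} with some $v$ that is real-analytic near $\Lambda_\alpha$.
\end{thm}

The source of all these examples is homological. Fix a trapping region $U$ of a hyperbolic attractor $\Lambda$. Let $r(\Lambda)$ be the dimension of the subspace of $H_1(U;\Q)$ spanned by the periodic orbits in $\Lambda$. We say that $\Lambda$ \emph{has a cross-section} if there is a smooth map $\theta_1:U\to\R/\Z$ with $d\theta_1(X)>0$ on $\Lambda$.

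\begin{thm}\label{classification}
For a hyperbolic attractor $\Lambda$ of a $C^\infty$ flow, in any dimension, the following are equivalent:
\begin{enumerate}
\item after some $C^\infty$ time change, $\Lambda$ is topologically mixing and jointly integrable;
\item $\Lambda$ has a cross-section and $r(\Lambda)\geq2$.
\end{enumerate}
In this case, given a positive function $\epsilon(t)\to0$, the time change can be chosen so that every invariant probability measure on $\Lambda$ satisfies \eqref{eq-slow} for some $C^\infty$ function $v$.
\end{thm}

For an Anosov flow, condition (2) would require an Anosov diffeomorphism with eigenvalue $1$ on first cohomology. No such diffeomorphism is known, and Hirsch \cite{Hi} excluded it on a large class of manifolds. We shall see that the suspension of a Plykin attractor does satisfy (2).

Our method is to measure time by a closed $1$-form with incommensurable periods. The use of closed forms to describe cross-sections goes back to Schwartzman \cite{Sc}, and Fried \cite{F1,F2} studied the cone of their classes and the associated reparametrizations. In a symbolic model, such a time change has a locally constant roof function up to a coboundary, so the resonance responsible for slow mixing is that of Ruelle and Pollicott. That a jointly integrable attractor must have such a model was observed in \cite{FMT,DV}. What we add is that mixing attractors of this kind exist, together with a description of when they do.

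The paper is organized in the following way. Section \ref{prelim} collects definitions and the known results that we use. In Section \ref{sec-int} we construct the attractors and prove Theorem \ref{integrable}. In Section \ref{sec-slow} we obtain a lower bound on correlations (Proposition \ref{lower}) and deduce Theorems \ref{slow} and \ref{polynomial}. Section \ref{sec-further} contains the proof of Theorem \ref{classification} and an application to the counting of closed orbits (Corollary \ref{counting}).

\section{Preliminaries}\label{prelim}

\subsection{Hyperbolic attractors}\label{attractors}

Smooth means $C^\infty$, and $\T=\R/\Z$. We refer to \cite{FH,KH} for the standard facts in this subsection.

A compact invariant set $\Lambda$ without zeros of $X$ is \emph{hyperbolic} if there are an invariant splitting $T_\Lambda M=E^s\oplus\R X\oplus E^u$ and constants $C,c>0$ such that
\[
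\|D\varphi_t|_{E^s}\|\leq Ce^{-ct}\quad\text{and}\quad\|D\varphi_{-t}|_{E^u}\|\leq Ce^{-ct}\qquad(t\geq0).
\]
A \emph{trapping region} for $\Lambda$ is a compact neighborhood $U$ with smooth boundary, along which $X$ points inward, such that $\bigcap_{t\geq0}\varphi_t(U)=\Lambda$. A hyperbolic attractor has arbitrarily small trapping regions. Its periodic orbits are dense, and it contains the strong unstable manifolds $W^u(x)$ of its points. The strong stable manifolds $W^s(x)$, $x\in\Lambda$, foliate its basin. A flow is \emph{Axiom A} if its non-wandering set consists of finitely many hyperbolic zeros and a hyperbolic set in which periodic orbits are dense.

A \emph{time change} replaces $X$ by $gX$, where $g$ is smooth and positive. It preserves Axiom A, hyperbolic attractors, and weak stable manifolds.

Hyperbolic attractors have \emph{local product structure}. For nearby $x,z\in\Lambda$ there is a unique small number $t_x(z)$, continuous in $z$, such that
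\begin{equation}\label{eq-lps}
W^u_{loc}(\varphi_{t_x(z)}(x))\cap W^s_{loc}(z)\neq\emptyset,
\end{equation}
and the intersection is a single point of $\Lambda$. We call $\Lambda$, or its pair of strong foliations, \emph{jointly integrable} if $W^u_{loc}(y)$ meets $W^s_{loc}(z)$ whenever $x\in\Lambda$ and the points $y\in W^s_{loc}(x)\cap\Lambda$ and $z\in W^u_{loc}(x)$ are within a fixed small distance of $x$.

\begin{thm}[Structural stability]\label{stability}
Let $\Lambda$ be a hyperbolic attractor of $X$. A vector field sufficiently $C^1$-close to $X$ on a trapping region has a hyperbolic attractor $\Lambda'$ in that region. There is a homeomorphism $\Lambda\to\Lambda'$, uniformly close to the inclusion, which sends oriented orbits to oriented orbits.
\end{thm}

\begin{thm}[Liv\v sic]\label{livsic}
Let $\Lambda_0$ be a transitive locally maximal hyperbolic set of a diffeomorphism $f$, and let $c:\Lambda_0\to\R$ be H\"older. If the sum of $c$ over every periodic orbit is zero, then $c=h\circ f-h$ for a continuous function $h:\Lambda_0\to\R$.
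\end{thm}

\subsection{Mixing}

The attractor $\Lambda$ is \emph{topologically mixing} if for all non-empty open sets $O_1,O_2\subset\Lambda$ we have $\varphi_t(O_1)\cap O_2\neq\emptyset$ for all large $t$. Equilibrium states are always those of H\"older potentials. We write $\ell(\gamma)$ for the least period of a periodic orbit $\gamma$.

\begin{thm}\cite{Bo,BR,PP}\label{mixing}
A hyperbolic attractor $\Lambda$ is topologically mixing if and only if the numbers $\ell(\gamma)$, $\gamma\subset\Lambda$, do not all lie in a cyclic subgroup of $\R$. In that case every equilibrium state is mixing, and the number $\pi(T)$ of periodic orbits with $\ell(\gamma)\leq T$ satisfies $\pi(T)\sim e^{hT}/(hT)$, where $h>0$ is the topological entropy.
\end{thm}

The next theorem is used only for the upper bound in Theorem \ref{polynomial}(2).

\begin{thm}\cite{D2}\label{rapid}
Suppose that a hyperbolic attractor contains two periodic orbits whose ratio of periods is Diophantine. Then $\rho_{\mu,v}(t)=O(t^{-N})$ for every equilibrium state $\mu$, every smooth function $v$, and every $N$.
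\end{thm}

\section{Joint integrability}\label{sec-int}

The goal of this section is Theorem \ref{integrable}. We first describe a structure that forces both joint integrability and mixing, and then find it on an explicit attractor.

\subsection{Phase maps}

Let $\Lambda$ be a hyperbolic attractor of $X$, and let $\theta=(\theta_1,\theta_2)$ be a smooth map from a neighborhood of $\Lambda$ to $\T^2$. The \emph{winding vector} of a periodic orbit $\gamma\subset\Lambda$ is
\[
(n_\gamma,m_\gamma)=\Big(\int_\gamma d\theta_1,\int_\gamma d\theta_2\Big)\in\Z^2 .
\]

\begin{defn}
The map $\theta$ is a \emph{phase map of slope} $\alpha\in\R$ if the winding vectors span $\R^2$ and the closed form $\omega_\alpha=d\theta_1+\alpha\,d\theta_2$ satisfies $\omega_\alpha(X)=1$ on a neighborhood of $\Lambda$.
\end{defn}

For a phase map, integration of $\omega_\alpha$ along periodic orbits gives
\begin{equation}\label{eq-period}
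\ell(\gamma)=n_\gamma+\alpha m_\gamma .
\end{equation}

\begin{prop}\label{phase}
Suppose that $\Lambda$ has a phase map of slope $\alpha$. Then the local strong stable and unstable manifolds are tangent to $\ker\omega_\alpha$, and $\Lambda$ is jointly integrable. Moreover, $\Lambda$ is topologically mixing if and only if $\alpha$ is irrational.
\end{prop}

\begin{proof}
By Cartan's formula, $L_X\omega_\alpha=d(\omega_\alpha(X))+i_Xd\omega_\alpha=0$ near $\Lambda$. If a vector $e$ is tangent to a local strong stable manifold, then $\omega_\alpha(e)=\omega_\alpha(D\varphi_te)\to0$ as $t\to+\infty$. Hence $\omega_\alpha(e)=0$. The same holds for unstable manifolds, with $t\to-\infty$.

Let $x,y,z$ be as in the definition of joint integrability, and let $H$ be a primitive of $\omega_\alpha$ near $x$. It is constant on local strong manifolds, so $H(y)=H(x)=H(z)$. Since $H\circ\varphi_t=H+t$ for small $t$, evaluation at the intersection point in \eqref{eq-lps} gives $H(y)+t_y(z)=H(z)$. Thus $t_y(z)=0$, which is joint integrability.

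If $\alpha=p/q$, then all periods lie in $q^{-1}\Z$ by \eqref{eq-period}. If $\alpha$ is irrational, the homomorphism $(n,m)\mapsto n+\alpha m$ is injective on $\Z^2$, so the periods generate a group of rank two. Theorem \ref{mixing} gives the last assertion.
\end{proof}

\begin{lem}\label{timechange}
Suppose that $d\theta_1(X)>0$ on $\Lambda$ and that the winding vectors span $\R^2$. Then, for every sufficiently small $|\alpha|$, there is a time change of $X$ for which $\theta$ is a phase map of slope $\alpha$.
\end{lem}

\begin{proof}
For small $|\alpha|$ we have $\omega_\alpha(X)>0$ near $\Lambda$. Multiply $X$ by a smooth positive function that equals $1/\omega_\alpha(X)$ near $\Lambda$. The winding vectors are unchanged.
\end{proof}

\subsection{A Plykin attractor}

We use Plykin's attractor \cite{Ply}, obtained as a quotient of a derived-from-Anosov map of Smale, as in \cite[Section 17.2]{KH}. The construction is classical. We include it because we need a smooth stable foliation and a normal form at infinity.

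\begin{prop}\label{plykin}
There are $\lambda>1$ and an orientation-preserving smooth diffeomorphism $f$ of $\C$ such that:
\begin{enumerate}
\item $f(w)=\lambda^{-2}w$ for large $|w|$;
\item the non-wandering set consists of three hyperbolic fixed sources, one of which is $0$, and a topologically mixing hyperbolic attractor $\Lambda_0$ with $\dim E^s=\dim E^u=1$;
\item the basin of $\Lambda_0$ is the complement of the sources, and it has a smooth invariant foliation whose leaves contain the local stable manifolds.
\end{enumerate}
\end{prop}

\begin{proof}
Let $A=\left(\begin{smallmatrix}5&2\\2&1\end{smallmatrix}\right)$ act on $\T^2$. Its eigenvalues are $\lambda=3+2\sqrt2$ and $\lambda^{-1}$, and its eigenlines are orthogonal with irrational slopes. It fixes each of the four points of $\mathcal P=(\frac12\Z)^2/\Z^2$. Around each of them take orthonormal coordinates $(\xi,\zeta)$ in which $A(\xi,\zeta)=(\lambda\xi,\lambda^{-1}\zeta)$. Choose $r>0$ so that the four boxes $|\xi|,|\zeta|\leq r$ are embedded and disjoint.

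Let $a:\R\to[0,1]$ be smooth, even, non-increasing in $|\xi|$, equal to $1$ near $0$, and supported in $(-r,r)$. For $\delta>0$ much smaller than $r/\lambda^2$, choose a smooth odd function $b$ supported in $(-r,r)$ such that
\begin{itemize}
\item $b'=\lambda^2-1$ on $[0,\delta]$;
\item $b'$ is non-increasing on $[0,2\delta]$;
\item $-1<b'\leq0$ on $[2\delta,r]$.
\end{itemize}
Put $\psi_\xi(\zeta)=\zeta+a(\xi)b(\zeta)$. Let $\Psi$ be the diffeomorphism given by $(\xi,\zeta)\mapsto(\xi,\psi_\xi(\zeta))$ in the boxes and by the identity elsewhere, and set $F=A\circ\Psi$.

The map $F$ commutes with $-\mathrm{Id}$ and preserves the foliation by stable lines of $A$. Near each point of $\mathcal P$ it is the homothety of ratio $\lambda$. Let $\widehat\Lambda$ be the set of points whose backward orbit does not converge to a point of $\mathcal P$. The complement of four small open discs around $\mathcal P$ is mapped into its own interior, and the intersection of its forward images is $\widehat\Lambda$. Hence $\widehat\Lambda$ is a compact attracting set with basin $\T^2\setminus\mathcal P$.

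We first check hyperbolicity. The derivative of $F$ along stable lines is $(1+ab')/\lambda$ in the boxes and $1/\lambda$ elsewhere. It is at least $1$ exactly on the four copies of the compact set
\[
K=\{(\xi,\zeta): a(\xi)b'(\zeta)\geq\lambda-1\}\subset\{|\zeta|<2\delta\}.
\]
Let $(\xi,\zeta)\in K$, say with $\zeta\geq0$. Its preimage under $F$ is $(\xi/\lambda,\zeta')$, where $\psi_{\xi/\lambda}(\zeta')=\lambda\zeta$. By the monotonicity of $a$ and $b'$, we have $\psi_{\xi/\lambda}'\geq\lambda$ on $[0,\zeta]$. Therefore $0\leq\zeta'\leq\zeta$, and the preimage is again in $K$. The backward orbit thus converges to a point $(0,\zeta_*)\in K$ with $\psi_0(\zeta_*)=\lambda\zeta_*$. Since $\psi_0'\geq\lambda$ on $[0,\zeta_*]$ and $\psi_0'(0)=\lambda^2$, this forces $\zeta_*=0$.

So $K$ is disjoint from $\widehat\Lambda$, and $DF$ uniformly contracts the stable direction of $A$ over $\widehat\Lambda$. On the quotient line bundle it acts as multiplication by $\lambda$. Hence $\widehat\Lambda$ is hyperbolic, and its local stable manifolds are segments of stable lines.

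Next we check mixing. Let $O_1,O_2\subset\widehat\Lambda$ be non-empty and open. As $\widehat\Lambda$ is attracting, $O_1$ contains an unstable arc $I$. This arc is transverse to a minimal linear foliation, so it meets every sufficiently long segment of a stable line. Take $y\in O_2$ and a stable segment $J$ centered at $y$ with $J\cap\widehat\Lambda\subset O_2$.

We claim that the length of $F^{-n}(J)$ tends to infinity. This is clear if one half of $J$ lies in $\widehat\Lambda$. Otherwise, choose $z_1,z_2\in J\setminus\widehat\Lambda$ on opposite sides of $y$. If the segments $F^{-n}([z_1,z_2])$ had bounded length along a subsequence, they would accumulate on a stable segment with both endpoints in $\mathcal P$. That segment would contain a point of $\widehat\Lambda$ and so have positive length. This contradicts the irrationality of the slope and proves the claim. It follows that $F^n(I)\cap J\neq\emptyset$, and hence $F^n(O_1)\cap O_2\neq\emptyset$, for all large $n$.

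Finally, the quotient $\T^2/\pm\mathrm{Id}$ is a sphere, with chart $(\xi+i\zeta)^2$ near each point of $\mathcal P$. In these charts the induced map $f$ is multiplication by $\lambda^2$, so $f$ is a smooth diffeomorphism. Identify the complement of one source with $\C$, using the coordinate $w=(\xi+i\zeta)^{-2}$ near that source and placing a second source at $0$. The image $\Lambda_0$ of $\widehat\Lambda$ and the image of the linear stable foliation have the required properties.
\end{proof}

\subsection{Winding of periodic orbits}\label{winding}

We now suspend $f$. The diffeomorphism $g=\lambda^2f$ of $\C$ is compactly supported and fixes $0$. By Smale's theorem \cite{Sm}, the group of compactly supported diffeomorphisms of the plane is connected. Evaluation at $0$ is a fibration over the simply connected space $\C$, so the stabilizer of $0$ is connected too. Choose a smooth compactly supported isotopy $g_t$, $t\in[0,1]$, which fixes $0$, equals the identity for $t$ near $0$, and equals $g$ for $t$ near $1$.

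Let $V_t$ be the time-dependent vector field generating $\lambda^{-2t}g_t$. Then $V_t(0)=0$, and $V_t(w)=-2w\log\lambda$ if $|w|$ is large or $t$ is near $0$ or $1$. Hence
\[
Z=\partial_\tau+V_\tau(w)
\]
is a smooth vector field on $\C\times\T$, whose return map to $\{\tau=0\}$ is $f$. Its non-wandering set consists of three repelling periodic orbits, one of which is $\{0\}\times\T$, and the suspension $\Lambda$ of $\Lambda_0$. The latter is a hyperbolic attractor with a smooth weak stable foliation. On the neighborhood $(\C\setminus\{0\})\times\T$ of $\Lambda$, define
\begin{equation}\label{eq-theta}
\theta_1=\tau,\qquad\theta_2=\frac{\arg w}{2\pi}.
\end{equation}
Then $d\theta_1(Z)=1$. The essential point is that periodic orbits do not all turn around $\{0\}\times\T$ at the same average speed.

\begin{lem}\label{span}
The winding vectors of the periodic orbits of $Z$ in $\Lambda$ span $\R^2$.
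\end{lem}

\begin{proof}
For $w\neq0$, let $c(w)$ be the integral of $d\theta_2$ along the orbit of $(w,0)$ up to time $1$. The function $c$ is smooth, and
\[
\frac{f(w)}{|f(w)|}=e^{2\pi ic(w)}\frac{w}{|w|}.
\]
A point $w\in\Lambda_0$ of least period $n$ gives the winding vector $\big(n,\sum_{j=0}^{n-1}c(f^jw)\big)$.

Suppose that all these vectors are proportional to one vector $(1,\beta)$. By Theorem \ref{livsic}, $c-\beta=h\circ f-h$ on $\Lambda_0$ for a continuous real function $h$. Then
\[
\chi(w)=e^{-2\pi ih(w)}\frac{w}{|w|}
\]
satisfies $\chi\circ f=e^{2\pi i\beta}\chi$ on $\Lambda_0$. The continuous function $\chi(w)/\chi(w')$ is invariant under $f\times f$, which is transitive on $\Lambda_0\times\Lambda_0$ because $f$ is mixing. Hence $\chi$ is constant.

Thus $\arg w$ has a continuous real determination on $\Lambda_0$. By the Tietze extension theorem it has one on a neighborhood $O$ of $\Lambda_0$, so no loop in $O$ winds around $0$. A small circle $S$ centered at $0$ is a compact subset of the basin of $\Lambda_0$, and therefore $f^n(S)\subset O$ for large $n$. But $f^n$ is an orientation-preserving homeomorphism of $\C$ fixing $0$, so $f^n(S)$ winds once around $0$. This is a contradiction.
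\end{proof}

\subsection{Realization on closed manifolds}

It remains to place the attractor in an arbitrary manifold.

\begin{prop}\label{closed}
Let $M$ be a closed manifold of dimension $d\geq3$. For every sufficiently small $|\alpha|$, there is a smooth Axiom A flow on $M$ with a hyperbolic attractor that has a phase map of slope $\alpha$. Moreover, $\dim E^u=1$ and the strong stable foliation of the basin is smooth.
\end{prop}

\begin{proof}
We use a standard replacement. Let $D\subset M$ be a compact smooth domain. Suppose that a field $X_0$ on $M$ and a field $X_1$ on $D$ both point inward along $\partial D$. In a thin collar of $\partial D$ inside $D$, both increase the distance to $\partial D$. A convex interpolation in the collar gives a field equal to $X_0$ outside $D$ and to $X_1$ beyond the collar. Orbits cross the collar only inward, so no new non-wandering points appear.

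Start with a Morse--Smale gradient field on $M$. Replace it in a ball around a sink by the field
\[
\dot z=(1-|z|^2+i)z,\qquad\dot y=-y
\]
on a large ball in $\C\times\R^{d-2}$. The sink is thereby replaced by a hyperbolic zero and an attracting periodic orbit. The new field points inward along the boundary of the solid torus $D=\{(|z|-1)^2+|y|^2\leq1/4\}$.

Now take the product of $Z$ with the contraction $\dot y=-y$ of $\R^{d-3}$. For large $R$, it points inward along the boundary of $\{|w|^2+|y|^2\leq R^2\}\times\T$, and this solid torus contains its non-wandering set. Insert it in place of $D$. We obtain an Axiom A field on $M$ with a hyperbolic attractor $\Lambda$, for which $\dim E^u=1$ and the weak stable foliation $\mathcal F$ is smooth near $\Lambda$.

By Lemmas \ref{span} and \ref{timechange}, the map \eqref{eq-theta} is a phase map of slope $\alpha$ for a time change $X$ of this field. The time change preserves $\mathcal F$. Since $X$ is tangent to $\mathcal F$ and $\omega_\alpha(X)=1$, the distribution $T\mathcal F\cap\ker\omega_\alpha$ is smooth of rank $d-2$. By Proposition \ref{phase}, it is the tangent distribution of the strong stable foliation near $\Lambda$. This foliation is therefore smooth near $\Lambda$, and by invariance it is smooth on the whole basin.
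\end{proof}

\begin{proof}[Proof of Theorem \ref{integrable}]
Take a small irrational $\alpha$ in Proposition \ref{closed}. By Proposition \ref{phase}, the attractor is jointly integrable and topologically mixing.
\end{proof}

\section{Slow mixing}\label{sec-slow}

In this section we prove Theorems \ref{slow} and \ref{polynomial}. Both rest on a lower bound for correlations that holds for every phase map and every invariant measure.

\subsection{Almost eigenfunctions}

Let $\Lambda$ be a hyperbolic attractor with a phase map $\theta$ of slope $\alpha$. Set
\[
L=1+\max_\Lambda|d\theta_2(X)|,\qquad\kappa=\frac1{8\pi L},\qquad e_{p,q}=e^{2\pi i(q\theta_1+p\theta_2)}\quad(p,q\in\Z).
\]
When $p/q$ is close to $\alpha$, the function $e_{p,q}$ behaves like an eigenfunction for a long time.

\begin{lem}\label{almost}
Let $p,q,T$ be integers with $q,T\geq1$ and $T|p-q\alpha|\leq\kappa$. For every invariant probability measure $\mu$ on $\Lambda$, one of the functions $v=\operatorname{Re}e_{p,q}$ and $v=\operatorname{Im}e_{p,q}$ satisfies $\rho_{\mu,v}(T)\geq1/4$.
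\end{lem}

\begin{proof}
Write $e=e_{p,q}$. Since $\omega_\alpha(X)=1$, we have
\[
(q\,d\theta_1+p\,d\theta_2)(X)=q+(p-q\alpha)\,d\theta_2(X).
\]
Integrating along orbits in $\Lambda$, we obtain
\[
|e\circ\varphi_t-\exp(2\pi iqt)\,e|\leq2\pi L|p-q\alpha|\,t\leq\tfrac14\qquad(0\leq t\leq T).
\]
For $t=1/(2q)$ this says $|e\circ\varphi_t+e|\leq1/4$, so $|\int e\,d\mu|\leq1/8$ by invariance. For $t=T$ it says $|e\circ\varphi_T-e|\leq1/4$. Therefore
\[
\rho_{\mu,\operatorname{Re}e}(T)+\rho_{\mu,\operatorname{Im}e}(T)
=\operatorname{Re}\int\bar e\cdot(e\circ\varphi_T)\,d\mu-\Big|\int e\,d\mu\Big|^2
\geq\frac34-\frac1{64}>\frac12 .
\]
\end{proof}

A category argument combines these functions into a single observable.

\begin{lem}\label{baire}
Let $p_n,q_n,T_n$ be integers as in Lemma \ref{almost}, and let $\epsilon_n>0$ tend to $0$. For every invariant probability measure $\mu$ on $\Lambda$, there are complex numbers $c_n$ with $\sum_n|c_n|\epsilon_n^{-1/4}\leq1$ such that $v=\operatorname{Re}\sum_nc_ne_{p_n,q_n}$ satisfies
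\[
\limsup_{n\to\infty}\frac{|\rho_{\mu,v}(T_n)|}{\epsilon_n}=\infty .
\]
\end{lem}

\begin{proof}
Let $\mathcal B$ be the real Banach space of complex sequences $c$ with finite norm $\|c\|=\sum_n|c_n|\epsilon_n^{-1/4}$. Put $v_c=\operatorname{Re}\sum_nc_ne_{p_n,q_n}$. Each $Q_n(c)=\rho_{\mu,v_c}(T_n)/\epsilon_n$ is a continuous quadratic form on $\mathcal B$.

Suppose that $\sup_n|Q_n(c)|<\infty$ for every $c$. By Baire's theorem, the $Q_n$ are uniformly bounded on a ball, say with center $c^0$. The identity
\[
2Q_n(c)=Q_n(c^0+c)+Q_n(c^0-c)-2Q_n(c^0)
\]
and homogeneity show that they are uniformly bounded on the unit ball. Now consider the two unit vectors whose only non-zero entry is $c_n=\epsilon_n^{1/4}$ or $c_n=-i\epsilon_n^{1/4}$. By Lemma \ref{almost}, one of them has $Q_n(c)\geq\epsilon_n^{-1/2}/4$, which tends to infinity. This contradiction gives a sequence $c$ with $\sup_n|Q_n(c)|=\infty$, and we normalize it.
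\end{proof}

\begin{prop}\label{lower}
For every positive function $\epsilon(t)\to0$ there is a residual set $\mathcal R_\epsilon\subset\R\setminus\Q$ with the following property. Let $\Lambda$ have a phase map $\theta$ of irrational slope $\alpha$, and let $\mu$ be an invariant probability measure on $\Lambda$. Then:
\begin{enumerate}
\item $\mu$ does not mix exponentially;
\item if $\alpha$ is Liouville, there is a smooth function $v$ such that $\rho_{\mu,v}(t)$ is not $O(t^{-b})$ for any $b>0$;
\item if $\alpha\in\mathcal R_\epsilon$, there is a real-analytic function $G$ on $\T^2$ such that $v=G\circ\theta$ satisfies \eqref{eq-slow}.
\end{enumerate}
\end{prop}

\begin{proof}
In each case we apply Lemma \ref{baire} with $q_n$ strictly increasing, after discarding finitely many terms. The resulting function is $v=G\circ\theta$, where
\[
G(x_1,x_2)=\operatorname{Re}\sum_nc_ne^{2\pi i(q_nx_1+p_nx_2)},\qquad|c_n|\leq\epsilon_n^{1/4},\qquad p_n=O(q_n).
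\]
Thus $G$ is smooth if $\epsilon_n=O(q_n^{-N})$ for every $N$, and real-analytic if $\epsilon_n\leq e^{-4q_n}$. A cutoff extends $v$ to a smooth function on the ambient manifold without changing it near $\Lambda$.

(1) By Dirichlet's theorem, choose $|p_n-q_n\alpha|\leq1/q_n$. Put $T_n=\lfloor\kappa q_n\rfloor$ and $\epsilon_n=\exp(-\sqrt{T_n})$. Then $v$ is smooth, and $\rho_{\mu,v}(t)$ is not $O(e^{-\sqrt t})$.

(2) Choose $q_n\geq2$ with $|p_n-q_n\alpha|\leq q_n^{-n}$. Put $T_n=\lfloor\kappa q_n^n\rfloor$ and $\epsilon_n=q_n^{-\sqrt n}$. Then $v$ is smooth, and for each $b>0$ we have $T_n^{-b}\leq\epsilon_n$ for large $n$.

(3) For each $q\geq1$ choose an integer $T(q)\geq q$ with $\epsilon(T(q))\leq e^{-4q}$. Define
\[
\mathcal R_\epsilon=(\R\setminus\Q)\cap\bigcap_{N\geq1}\ \bigcup_{q\geq N,\ p\in\Z}\Big\{\alpha:\ |p-q\alpha|<\frac1{qT(q)}\Big\}.
\]
Each union is open and contains $\Q$, so $\mathcal R_\epsilon$ is residual. For $\alpha\in\mathcal R_\epsilon$, take solutions $(p_n,q_n)$ of the displayed inequality with $q_n\geq1/\kappa$. Put $T_n=T(q_n)$ and $\epsilon_n=e^{-4q_n}$. Then $G$ is real-analytic, and \eqref{eq-slow} follows from $\epsilon(T_n)\leq\epsilon_n$.
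\end{proof}

\subsection{Proof of Theorem \ref{slow}}

The set $\mathcal R_\epsilon$ is dense, so we may apply Proposition \ref{closed} with $\alpha\in\mathcal R_\epsilon$. The attractor is topologically mixing by Proposition \ref{phase}. Proposition \ref{lower}(3) gives \eqref{eq-slow} for every invariant probability measure on it. This proves Theorem \ref{slow}, with a flow that also has all the properties in Theorem \ref{integrable}. \qed

\subsection{Proof of Theorem \ref{polynomial}}

A time change of a polynomial vector field is rarely polynomial. Instead, we approximate $Z$ inside the affine space of solutions of the equation $\omega_\alpha(\,\cdot\,)=1$.

\begin{proof}[Proof of Theorem \ref{polynomial}]
Let $Z$, $\Lambda$ and $\theta$ be as in Section \ref{winding}. Multiplying $w$ by a positive constant does not change $\theta$, so we may assume that $\Lambda$ has a trapping region $U\subset\{0<|w|<1\}\times\T$. The formulas
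\[
w=x^2+y^2-1+iz,\qquad\tau=\frac{\arg(x+iy)}{2\pi}
\]
identify the complement of the $z$-axis in $\R^3$ with $\{\operatorname{Re}w>-1\}\times\T$. We regard $U$ as a subset of $\R^3$ in this way. Then $\theta$ is real-analytic near $U$, and the vector fields
\[
N_j=(x^2+y^2)\,|w|^2\,\nabla\theta_j\quad(j=1,2),\qquad R=2\pi(x\partial_y-y\partial_x)
\]
are polynomial. The field $N_1$ has no zeros in $U$, and $d\theta_1(R)=1$, $d\theta_2(R)=0$.

Since $d\theta_1(Z)=1$, the field $Z-R$ is orthogonal to $N_1$. Hence, on $U$,
\[
Z=R+N_1\times B,\qquad\text{where}\quad B=\frac{(Z-R)\times N_1}{|N_1|^2}.
\]
By the Weierstrass theorem, choose a polynomial vector field $P$ that is $C^1$-close to $B$ on $U$. Define
\[
X=R+N_1\times P,\qquad Y=N_2\times P .
\]
The field $(N_1+\alpha N_2)\times P$ is orthogonal to $\nabla\theta_1+\alpha\nabla\theta_2$. Therefore, for every $\alpha$,
\[
\omega_\alpha(X+\alpha Y)=\omega_\alpha(R)=1\quad\text{on }U .
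\]

If $P$ is close enough to $B$ and $\alpha_0$ is small, then $X+\alpha Y$ is $C^1$-close to $Z$ on $U$ for $|\alpha|<\alpha_0$. Theorem \ref{stability} provides a hyperbolic attractor $\Lambda_\alpha$ and an orbit equivalence $\Lambda\to\Lambda_\alpha$ close to the inclusion. Corresponding periodic orbits have the same winding vector. By Lemma \ref{span}, $\theta$ is a phase map of slope $\alpha$ for $\Lambda_\alpha$.

Joint integrability and (1) now follow from Proposition \ref{phase}. For irrational $\alpha$, all equilibrium states are mixing by Proposition \ref{phase} and Theorem \ref{mixing}. The negative statements in (2) and (3), as well as the last assertion, are given by Proposition \ref{lower}.

Finally, let $\alpha$ be Diophantine. Take periodic orbits $\gamma,\gamma'$ with linearly independent winding vectors. By \eqref{eq-period},
\[
\frac{\ell(\gamma)}{\ell(\gamma')}=\frac{n_\gamma+\alpha m_\gamma}{n_{\gamma'}+\alpha m_{\gamma'}}
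\]
is the image of $\alpha$ under an element of $\mathrm{PGL}_2(\Q)$. Such a map is locally bi-Lipschitz and changes the denominators of nearby rationals by a bounded factor, so the ratio is Diophantine. Theorem \ref{rapid} gives the remaining statement in (2).
\end{proof}

\section{Further consequences}\label{sec-further}

We show here that the homological mechanism of Section \ref{sec-int} accounts for all mixing attractors that are jointly integrable. We then record its effect on the distribution of closed orbits.

\subsection{Classification}

The construction of a cross-section below adapts to attractors the argument of Plante \cite{Pl} for Anosov flows. It uses the rational approximation of closed forms from \cite{Sc,Ti}.

\begin{proof}[Proof of Theorem \ref{classification}]
Assume (2), and let $\theta_1:U\to\T$ give the cross-section. Its class is non-zero on the span of the periodic orbits. As this span has dimension at least two, there is a class in $H^1(U;\Z)$ whose restriction to the span is not a multiple of that of $\theta_1$. Represent it by a smooth map $\theta_2:U\to\T$. The winding vectors of $(\theta_1,\theta_2)$ then span $\R^2$. Apply Lemma \ref{timechange} with a small $\alpha\in\mathcal R_\epsilon$. Proposition \ref{phase} gives (1), and Proposition \ref{lower}(3) gives the last assertion of the theorem.

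Assume (1). Condition (2) is not affected by time changes, so we may suppose that $\Lambda$ is mixing and jointly integrable for $X$ itself. Consider the functions $t_x$ of \eqref{eq-lps}. They satisfy $t_x\circ\varphi_t=t_x+t$ for small $t$ and are constant on local strong stable sets. By joint integrability they are also constant on local strong unstable manifolds. Local product structure then shows that the difference of two of them is constant on all sufficiently small subsets of $\Lambda$.

Cover $\Lambda$ by finitely many small balls $B_i$ centered at points $x_i\in\Lambda$. Then $t_{x_i}-t_{x_j}$ equals a constant $c_{ij}$ on $\Lambda\cap\overline B_i\cap\overline B_j$ whenever this set is non-empty. Choose an open neighborhood $O\subset\bigcup_iB_i$ of $\Lambda$ so small that any two or three of the closed balls with a common point in $O$ have a common point in $\Lambda$. For such triples, $c_{ij}+c_{jk}=c_{ik}$. Let $(\eta_j)$ be a smooth partition of unity on $O$ subordinate to the balls, and put
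\[
H_i=\sum_j\eta_jc_{ij}\quad\text{on }B_i\cap O .
\]
We have $H_i-H_k=c_{ik}$ on overlaps. Hence the forms $dH_i$ define a smooth closed form $\omega$ on $O$, and the functions $t_{x_i}-H_i$ define a continuous function $u$ on $\Lambda$. For $x\in\Lambda$ and $T\geq0$ we obtain
\begin{equation}\label{eq-form}
\int_0^T\omega(X)(\varphi_tx)\,dt=T-u(\varphi_Tx)+u(x).
\end{equation}

For large $T$ we have $\varphi_t(U)\subset O$ for all $t\geq T$, so
\[
\omega'=\frac1T\int_T^{2T}\varphi_t^*\omega\,dt
\]
is a smooth closed form on $U$. By \eqref{eq-form}, $\int_\gamma\omega'=\ell(\gamma)$ for every periodic orbit $\gamma\subset\Lambda$, and $|\omega'(X)-1|\leq2\max|u|/T<1$ on $\Lambda$ if $T$ is large.

Since $U$ is a compact manifold, $\omega'$ can be uniformly approximated by closed forms with rational periods. A positive integer multiple of a good approximation equals $d\theta_1$ for a map $\theta_1:U\to\T$ with $d\theta_1(X)>0$ on $\Lambda$. So $\Lambda$ has a cross-section.

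If $r(\Lambda)\leq1$, the periodic orbits generate a cyclic subgroup of $H_1(U;\Z)$ modulo torsion. The numbers $\ell(\gamma)=\int_\gamma\omega'$ then lie in a cyclic subgroup of $\R$, contrary to Theorem \ref{mixing}. Hence $r(\Lambda)\geq2$.
\end{proof}

\subsection{Counting closed orbits}

For open sets of exponentially mixing attractors, Daltro and Varandas \cite{DV} obtain $\pi(T)=\mathrm{li}(e^{hT})+O(e^{cT})$ with $c<h$. On the mixing attractors constructed here, no continuous main term gives such an error, even when $\alpha$ is Diophantine.

\begin{cor}\label{counting}
Suppose that $\Lambda$ has a phase map of irrational slope. Then, for every continuous function $\Pi:(0,\infty)\to\R$,
\[
\limsup_{T\to\infty}\ T^2e^{-hT}\,|\pi(T)-\Pi(T)|>0 .
\]
\end{cor}

\begin{proof}
By Proposition \ref{phase} and Theorem \ref{mixing}, there is $c_1>0$ such that, for large $T$, at least $c_1e^{hT}/T$ periodic orbits have period in $(T,T+1]$. Such an orbit satisfies $|m_\gamma|\leq L(T+1)$, and by \eqref{eq-period} the integer $m_\gamma$ determines $n_\gamma$. So only $O(T)$ different periods occur in this interval. One of them is shared by at least $c_2e^{hT}/T^2$ orbits, with $c_2>0$ independent of $T$. The function $\pi-\Pi$ has a jump of at least this size there, which proves the corollary.
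\end{proof}

\end{document}
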